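\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\C}{{\mathbb C}}
\newcommand{\D}{{\mathbb D}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\ep}{\varepsilon}
\newcommand{\Ga}{\Gamma}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\artanh}{\operatorname{artanh}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{rmk}[theorem]{Remark}
\numberwithin{equation}{section}

\title{\bf Weierstrass Points over a Tower of Coverings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the Weierstrass points of a tower of coverings converging to the disc become equidistributed for the hyperbolic area. The result holds along every Benjamini--Schramm convergent sequence, in particular for modular curves, and for all line bundles whose number of sections is at least a fixed multiple of the genus. Under a spectral gap, we obtain equidistribution around every point of large injectivity radius.
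\end{abstract}

\section{Introduction}

Let $M$ be a compact Riemann surface of genus $g$, and let $L\to M$ be a holomorphic line bundle of degree $d$ with $N=\dim H^0(M,L)\geq1$. If $m_1<\dots<m_N$ are the vanishing orders at $x$ of the sections of $L$, the Weierstrass weight of $x$ is $\sum_i(m_i-i+1)$. These weights form the divisor $Z_L$ of the Wronskian, which is a section of $L^N\otimes K_M^{N(N-1)/2}$. Hence
\begin{equation}\label{deg}
\deg Z_L=Nd+N(N-1)(g-1).
\end{equation}
For $L=K_M$ one gets the $g^3-g$ classical Weierstrass points. When $M$ is fixed and $d\to\infty$, the Weierstrass points become dense by a theorem of Olsen \cite{Ol}, and they equidistribute for the Bergman metric by the theorem of Mumford and Neeman \cite{Mu,Ne}. A non-archimedean version is due to Amini \cite{Am}.

\medskip

This paper concerns the other natural limit, in which $M$ runs through a tower of coverings. There the Bergman metrics converge to a multiple of the hyperbolic metric (cf.\ \cite{Ka,Rh,BSW}), and Yuan and Zhu \cite{YZ} proved that the zeros of \emph{random} sections of a sufficiently positive bundle equidistribute. The problem is to decide whether the Weierstrass points do so too. It is of particular interest for modular curves. Their Weierstrass points have been studied at the cusps and modulo primes \cite{At,Og,Ro,AO}, but we know of no result on their limiting distribution in the upper half plane, not even density. The Wronskian is a single section, so no averaging is available. Neeman's argument uses the theta function of one fixed Jacobian. Moreover, convergence of the Bergman metrics does not by itself decide the problem (Remark \ref{example}).

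\medskip

Give the unit disc $\D$ the metric of curvature $-1$, with area element $dA$. For a lattice $\Ga\subset\operatorname{Aut}(\D)$, let $M$ be the compact Riemann surface obtained by adding the cusps to $\Ga\backslash\D$. We write $|E|$ for the area of $E\subset M$ and put
$$\iota(x)=\tfrac12\inf_{\gamma\in\Ga\setminus\{1\}}\dist(\tilde x,\gamma\tilde x),\qquad Y_t=\{x\in M:\iota(x)\geq t\},$$
where $\tilde x$ is a lift of $x$, and $\iota=0$ at the cusps.

\begin{definition}[cf.\ \cite{ABB}]
A sequence $\{M_j\}$ of such surfaces converges to $\D$, in the sense of Benjamini and Schramm, if $|Y_t(M_j)|/|M_j|\to1$ for every $t>0$.
\end{definition}

Our main theorem solves the problem for all such sequences.

\begin{theorem}\label{main}
Suppose that $\{M_j\}$ converges to $\D$. Let $L_j\to M_j$ be line bundles with $N_j=\dim H^0(M_j,L_j)\geq\theta g_j$ for some $\theta>0$, for instance $L_j=K_{M_j}$. Write $Z_j=Z_{L_j}$. Then
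$$\lim_{j\to\infty}\ \sup_\phi\left|\frac1{\deg Z_j}\int_{M_j}\phi\,dZ_j-\frac1{|M_j|}\int_{M_j}\phi\,dA\right|=0,$$
where $\phi$ runs over the functions $M_j\to[0,1]$ that are $1$-Lipschitz on $\Ga_j\backslash\D$.
\end{theorem}

The metric is not rescaled, so this is equidistribution at unit scale on surfaces of growing area. It has the following consequences for the classical Weierstrass points, counted with their weights.

\begin{cor}\label{cor}
\begin{enumerate}
\item[(i)] Let $q_j:M_j\to M_0$ be a tower of finite normal unramified coverings of a compact hyperbolic surface with $\bigcap_j\pi_1(M_j)=\{1\}$. Then $(g_j^3-g_j)^{-1}q_{j*}Z_{K_{M_j}}$ converges weakly to $dA/|M_0|$.
\item[(ii)] As $q\to\infty$, the Weierstrass points of $X_0(q)$, of $X_1(q)$ and of $X(q)$ equidistribute in $SL_2(\Z)\backslash\mathbb H$ for the measure $\frac3\pi y^{-2}dx\,dy$.
\item[(iii)] For a Weil--Petersson random surface of genus $g$ and $L=K_M$, the supremum in Theorem \ref{main} tends to $0$ in probability as $g\to\infty$.
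\end{enumerate}
\end{cor}

With a spectral gap, which congruence subgroups of $SL_2(\Z)$ have by \cite{Se}, no averaging over the surface is needed.

\begin{theorem}\label{local}
In Theorem \ref{main}, assume also that the nonzero spectrum of the Laplacian of $\Ga_j\backslash\D$ is bounded below by some $\lambda_*>0$ independent of $j$. Let $p_j:\D\to M_j$ be any uniformizing maps with $\iota(p_j(0))\to\infty$. Then $N_j^{-2}p_j^*Z_j$ converges weakly on $\D$ to $dA/4\pi$.
\end{theorem}

From \cite{YZ} we take the scheme of comparing a kernel on $M_j$ with its model on the universal covering, with an error governed by the injectivity radius, and deducing equidistribution of zeros. We apply it to the Bergman kernels of the bundles $L_j(-N_jP)$, $P\in M_j$, which also underlie Neeman's proof. Their degree is at most $g_j-1$, too low for the Poincar\'e series of \cite{YZ}. However, the model Bergman kernel then vanishes, so the upper half of Bergman stability, which goes back to \cite{Ka,DW}, suffices. It shows that the matrix of jets at $P$ has only $o(N_j)$ exponentially small singular values.

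The main difficulty is that even one small singular value could make the Wronskian arbitrarily small. We overcome it with a lower bound for Wronskians of holomorphic functions (Proposition \ref{wr}), which rests on a theorem of Karp and Purbhoo \cite{KP} about polynomials.

\medskip

\S2 fixes the notation and states the theorem of Karp and Purbhoo. The lower bound for Wronskians is proved in \S3. The Bergman kernel estimate is in \S4, and \S5 contains the proofs of the results above. A doubling estimate is deferred to the Appendix.

\section{Preliminaries and Background}

We usually drop the index $j$, and $o(\cdot)$ refers to $j\to\infty$. Along a convergent sequence $|M|\to\infty$, and we take $j$ so large that $|Y_2|\geq\max\{4\pi,|M|/2\}$.

\subsection{Metrics on Line Bundles}

We write $\Delta u$ for the conformally invariant measure $(u_{xx}+u_{yy})\,dx\,dy$. On $\D$ one has $\Delta\log(1-|z|^2)=-dA$. The function $\iota$ is $1$-Lipschitz. For $t\leq\iota(x)$, a \emph{centered coordinate} $z$ identifies the ball $B(x,t)$ isometrically with $\{|z|<\tanh(t/2)\}\subset\D$. By the Gauss--Bonnet formula,
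\begin{equation}\label{GB}
4\pi(g-1)\leq|M|.
\end{equation}

Let $\nu$ be the probability measure $|Y_2|^{-1}dA|_{Y_2}$. Given $P\in M$ and an integer $0\leq m\leq d$, solving a Poisson equation gives a metric $h=h_{P,m}$ on $L$, continuous off $P$, such that
\begin{equation}\label{metric}
\tfrac1{2\pi}\Delta\log|s|_h=\operatorname{div}(s)-m\delta_P-(d-m)\nu
\end{equation}
for all nonzero $s\in H^0(M,L)$. For $m=0$ we use one continuous metric $h_0$, independent of $P$. Put
$$\alpha=4\pi(d-m)/|Y_2|.$$
If $P\in Y_{t+2}$, then $B(P,t)\subset Y_2$, and on this ball $L$ has a holomorphic frame $e$ with
\begin{equation}\label{frame}
|e|_h^2=|z|^{-2m}(1-|z|^2)^\alpha
\end{equation}
in a centered coordinate at $P$.

Now let $t\leq\iota(x)$, and suppose that $m=0$ or $P\notin B(x,t)$. By (\ref{metric}), $|s|_h^2(1-|z|^2)^{-\alpha}$ is subharmonic in a centered coordinate at $x$. Therefore
\begin{equation}\label{mean}
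|s(x)|_h^2\leq\frac1{v(\alpha,t)}\int_{B(x,t)}|s|_h^2\,dA,\qquad v(\alpha,t)=\int_{|z|<\tanh(t/2)}(1-|z|^2)^\alpha dA.
\end{equation}
The function $v$ is continuous and decreasing in $\alpha$, and $v(1,t)=8\pi\log\cosh(t/2)$ tends to infinity with $t$.

\subsection{Wronskians and Pl\"ucker Coordinates}

For holomorphic functions $f_1,\dots,f_N$ and a set $S=\{m_1<\dots<m_N\}$ of nonnegative integers, put
$$W(f_1,\dots,f_N)=\det\Big(\frac{f_i^{(m)}}{m!}\Big)_{0\leq m<N},\qquad T_S=\det\Big(\frac{f_i^{(m)}(0)}{m!}\Big)_{m\in S}.$$
The numbers $m_i-i+1$ are the parts of a partition $\lambda$, whose size we denote by $\ell(S)$. Let $\chi^\lambda$ be the corresponding irreducible character of the symmetric group.

\begin{theorem}[\cite{KP}, Theorem 1.3]\label{KP}
Let $p_1,\dots,p_N$ be linearly independent polynomials with $\det(p_i^{(m)}(u))_{0\leq m<N}=c\prod_{i=1}^n(u+z_i)$. For each $S$, the number $c^{-1}\det(p_i^{(m)}(0))_{m\in S}$ is an eigenvalue of
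$$\beta^\lambda=\sum_{\substack{X\subset\{1,\dots,n\}\\ \#X=\ell(S)}}\ \Big(\prod_{i\notin X}z_i\Big)\sum_{\pi\in\mathfrak S_X}\chi^\lambda(\pi)\,\pi\ \in\C[\mathfrak S_n]$$
in an irreducible representation of $\mathfrak S_n$.
\end{theorem}

This extends work of Mukhin, Tarasov and Varchenko \cite{MTV}. We use only the following direct consequence, for which we claim no novelty.

\begin{cor}\label{KPcor}
If $p_1,\dots,p_N$ are linearly independent polynomials whose Wronskian has degree $n$, then for $\delta>0$ and $\ell=\ell(S)$,
$$|T_S|\leq\binom n\ell\delta^{-\ell}\max_{|u|=\delta}|W(p_1,\dots,p_N)(u)|.$$
\end{cor}

\begin{proof}
In a unitary representation, the inner sum in $\beta^\lambda$ is an orthogonal projection multiplied by $\ell!/\chi^\lambda(1)$. By Frobenius' formula, this factor equals $\prod_im_i!/\prod_{i<k}(m_k-m_i)$. Write $W=c'\prod(u+z_i)$, so that $c=c'\prod_{m<N}m!$. Since $\prod_{i<k}(m_k-m_i)\geq\prod_{m<N}m!$, Theorem \ref{KP} gives
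$$|T_S|\leq|c'|\sum_{\#X=\ell}\ \prod_{i\notin X}|z_i|\leq\binom n\ell\delta^{-\ell}|c'|\prod_{i=1}^n\max\{\delta,|z_i|\}.$$
By Jensen's formula, $|c'|\prod_i\max\{\delta,|z_i|\}$ is the geometric mean of $|W|$ on $|u|=\delta$.
\end{proof}

\section{Wronskians of a General Linear System on the Disc}

Let $H^2$ be the Hardy space, with $\|\sum a_n\zeta^n\|^2=\sum|a_n|^2$. Let $J:H^2\to\C^N$ send a function to its first $N$ coefficients. For $z\in\D$, set
$$\varphi_z(\zeta)=\frac{z+\zeta}{1+\bar z\zeta},\qquad U_zf(\zeta)=\frac{\sqrt{1-|z|^2}}{1+\bar z\zeta}f(\varphi_z(\zeta)).$$
The operator $U_z$ is unitary. The vector $JU_zf$ is obtained from $(f^{(m)}(z)/m!)_{m<N}$ by a triangular matrix with diagonal entries $(1-|z|^2)^{m+1/2}$. Hence
\begin{equation}\label{mob}
|\det(JU_zf_1,\dots,JU_zf_N)|=(1-|z|^2)^{N^2/2}|W(f_1,\dots,f_N)(z)|.
\end{equation}

Let $V\subset H^2$ have dimension $N$, and let $W_V$ be the Wronskian of an orthonormal basis $f_1,\dots,f_N$ of $V$. Denote the singular values of $JU_z|_V$ by $1\geq\sigma_1(z)\geq\dots\geq\sigma_N(z)$, and put
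$$Q_k(z)=\sigma_1(z)\cdots\sigma_{N-k}(z),\qquad Q_N(z)=1.$$
By (\ref{mob}),
\begin{equation}\label{upper}
Q_0(z)\leq|W_V(z)|\leq(1-|z|^2)^{-N^2/2}.
\end{equation}
The next proposition says that, after a small move of the base point, the $k$ smallest singular values cost little when $k/N$ is small.

\begin{prop}\label{wr}
For $A\geq1$ and $0<r\leq1/8$ there is $K=K(A,r)$ with the following property. If
\begin{equation}\label{doubling}
\|f\|\leq e^{AN}\max_{|\zeta|\leq1/4}|f(\zeta)|\qquad\text{for all }f\in V,
\end{equation}
then for every $0\leq k\leq N$,
$$\max_{|\zeta|\leq r}\log|W_V(\zeta)|\geq\log Q_k(0)-KN^2\sqrt{k/N}.$$
\end{prop}

\begin{proof}
Let $B=\lceil2A\rceil+3$, and choose $K\geq B$ with
\begin{equation}\label{K}
K>2B\big(6+\log(4K^2/r)\big).
\end{equation}
Put $\psi(k)=KN^2\sqrt{k/N}$ and
$$F(z,k)=\log Q_k(z)-\psi(k)-KN^2|z|/r,\qquad|z|\leq\tfrac14,\quad0\leq k\leq N.$$
Let $(z,k)$ be a point where $F$ is maximal. Since $F(0,N)=-KN^2$, we have $Q_k(z)>0$ and $|z|\leq r$. If $k=0$, the proposition follows from (\ref{upper}). We assume $k\geq1$ and derive a contradiction. Set
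$$x=k/N,\qquad\delta=xr/K,\qquad n_0=\lceil6KN/\sqrt x\,\rceil.$$

\textbf{Step 1}: Find a large minor of small weight.

Let $f\in V$ be a unit vector, and let $a_n(f)$ be the Taylor coefficients of $U_zf$. The image of $\{|\zeta|\leq1/2\}$ under $\varphi_z$ contains $\{|\zeta|\leq1/4\}$. So (\ref{doubling}) and the Cauchy--Schwarz inequality give
$$\tfrac12e^{-AN}\leq\max_{|\zeta|\leq1/2}|U_zf|\leq\tfrac2{\sqrt3}\Big[\Big(\sum_{n<BN}|a_n(f)|^2\Big)^{1/2}+2^{-BN}\Big].$$
As $2^{-BN}\leq e^{-AN}/8$, it follows that
\begin{equation}\label{rows}
\max_{n<BN}|a_n(f)|\geq e^{-BN}/\sqrt{BN}\geq e^{-2BN}.
\end{equation}

Regard the $a_n$ as elements of $V^*$. By the Cauchy--Binet formula, some $N-k$ of $a_0,\dots,a_{N-1}$ have a wedge product of norm at least $\binom Nk^{-1/2}Q_k(z)$. We add $k$ further functionals, one at a time. At each stage, apply (\ref{rows}) to a unit vector annihilated by those already chosen. This yields an $a_n$ with $n<BN$ at distance at least $e^{-2BN}$ from their span. We obtain a set $S\subset[0,BN)$ for which the minor of $U_zf_1,\dots,U_zf_N$ satisfies
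\begin{equation}\label{minor}
|T_S|\geq Q_k(z)e^{-3BkN},\qquad\ell(S)\leq BkN.
\end{equation}

\textbf{Step 2}: Pass to polynomials.

Let $p_i$ be the sum of the first $n_0$ terms of the Taylor series of $U_zf_i$. Since $n_0\geq BN$, the $p_i$ have the same minor $T_S\neq0$. In particular they are independent. Their Wronskian has degree $n\leq Nn_0$. Using $n_0\leq7KN/\sqrt x$ and $B\geq5$, we get
$$\binom n{\ell(S)}\delta^{-\ell(S)}\leq\Big(\frac{en_0}{Bk\delta}\Big)^{BkN}\leq\Big(\frac{4K^2}{rx^{5/2}}\Big)^{BkN}.$$
Also $(1-\delta^2)^{N^2/2}\geq e^{-kN}$. By Corollary \ref{KPcor}, (\ref{mob}) and (\ref{minor}), there is a point $w$ with $|w|=\delta$ at which $\Theta=|\det(JU_wp_1,\dots,JU_wp_N)|$ satisfies
\begin{equation}\label{low}
\log\Theta\geq\log Q_k(z)-kN-BkN\Big(3+\log\frac{4K^2}{rx^{5/2}}\Big).
\end{equation}

\textbf{Step 3}: Estimate the effect of the truncation.

Suppose that $R\in H^2$ has norm at most $1$ and vanishes to order $n_0$ at $0$. Then $|R|\leq\frac2{\sqrt3}2^{-n_0}$ on $|\zeta|\leq1/2$, so $|U_wR|\leq2^{1-n_0}$ on $|\zeta|=1/4$. Therefore
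$$\|JU_wR\|\leq\eta:=2^{2N+1-n_0}\leq e^{-2KN/\sqrt x}.$$
Thus the linear map $f_i\mapsto JU_wp_i$ differs from $JU_wU_z|_V$ by at most $\eta$ in operator norm.

Put $z'=\varphi_z(w)$, so that $|z'|\leq|z|+\delta\leq1/4$. The operator $U_wU_z$ equals $U_{z'}$ followed by a unitary operator that is diagonal in the monomials. Hence $JU_wU_z|_V$ has singular values $\sigma_i(z')$, and
$$\Theta\leq\prod_{i=1}^N(\sigma_i(z')+\eta)\leq\sum_{l=0}^N\binom Nl\eta^lQ_l(z').$$

\textbf{Step 4}: Use the maximality.

The inequality $F(z',l)\leq F(z,k)$ gives
$$Q_l(z')\leq Q_k(z)\exp\{\psi(l)-\psi(k)+kN\}.$$
If $l\leq k/4$, then $\psi(l)\leq\psi(k)/2$. If $l>k/4$, then $\psi(l)\leq2KNl/\sqrt x$, so $\eta^le^{\psi(l)}\leq1$. Since $2^N\leq e^{kN}$, we conclude that
$$\log\Theta\leq\log Q_k(z)+2kN-\psi(k)/2.$$
Compare this with (\ref{low}) and divide by $N^2\sqrt x$. As $\sqrt x\log(1/x)\leq2/e$,
$$\frac K2\leq\sqrt x\Big(3+3B+B\log\frac{4K^2}r+\frac52B\log\frac1x\Big)\leq B\Big(6+\log\frac{4K^2}r\Big).$$
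This contradicts (\ref{K}).
\end{proof}

\section{Line Bundles of Critical Degree}

From now on $\{M_j\}$ converges to $\D$. The following lemma is the form of Bergman stability that we need. Its data $L,P,m,U$ may depend on $j$ arbitrarily, so the conclusion is uniform in them.

\begin{lem}\label{dim}
Suppose that $0\leq d-m\leq|M|/4\pi$.
\begin{enumerate}
\item[(a)] If $m=0$, then $\dim H^0(M,L)=o(|M|)$.
\item[(b)] Fix $0<b<b'$ and $\Lambda>0$. Let $P\in Y_{b'+2}$, $D=B(P,b)$, $h=h_{P,m}$ and
$$\|s\|_D^2=\int_{Y_1\setminus D}|s|_h^2\,dA.$$
Let $U\subset H^0(M,L)$ be a subspace such that $|s(x)|_h^2\leq\Lambda\|s\|_D^2$ whenever $s\in U$ and $b\leq\dist(x,P)\leq b'$. Then $\dim U=o(|M|)$.
\end{enumerate}
\end{lem}

\begin{proof}
We prove (b). The same argument with $D=\emptyset$ proves (a). Note that $\alpha\leq|M|/|Y_2|\leq2$ and $\limsup\alpha\leq1$. For an orthonormal basis $\{s_i\}$ of $U$, the Bergman kernel on the diagonal is
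$$\Pi_U(x)=\sum_i|s_i(x)|_h^2=\sup\{|s(x)|_h^2:\ s\in U,\ \|s\|_D=1\}.$$

By (\ref{metric}), $\log|s|_h$ is subharmonic off $Y_2$. So the maximum of $|s|_h$ over $M\setminus D$ is attained at a point $x\in Y_2\setminus D$. If $\dist(x,P)\leq b'$, we use the hypothesis. Otherwise we use (\ref{mean}) on the ball of radius $\min\{1,b'-b\}$ about $x$, which lies in $Y_1\setminus D$. It follows that $\Pi_U\leq\Lambda'$ on $M\setminus D$, where $\Lambda'$ depends only on $\Lambda,b,b'$.

Now fix $t>0$. If $x\in Y_{t+1}\setminus B(P,b+t)$, then $B(x,t)\subset Y_1\setminus D$, and (\ref{mean}) gives $\Pi_U(x)\leq1/v(\alpha,t)$. Hence
$$\dim U=\int_{Y_1\setminus D}\Pi_U\,dA\leq\frac{|M|}{v(\alpha,t)}+\Lambda'\big(|M\setminus Y_{t+1}|+|B(P,b+t)|\big).$$
Thus $\limsup\dim U/|M|\leq1/v(1,t)$, and we let $t\to\infty$.
\end{proof}

Apply (a) to a bundle of degree $\lfloor|M|/4\pi\rfloor$. The Riemann--Roch theorem and (\ref{GB}) then give the known relation $g\sim|M|/4\pi$.

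Let $L$ now be as in Theorem \ref{main}. Then $N\to\infty$, and Riemann--Roch and (\ref{deg}) yield
\begin{equation}\label{num}
0\leq d-N\leq g-1,\qquad d\leq(1+1/\theta)N,\qquad\deg Z_L\sim N^2|M|/4\pi.
\end{equation}
For $0<\rho<1$, put $\rho'=(1+\rho)/2$ and $t(\rho)=3+2\artanh\rho'$. Let $P\in Y_{t(\rho)}$ and $m\in\{0,N\}$. Using the frame (\ref{frame}), write each section as
$$s=f(\zeta)\,e,\qquad\zeta=z/\rho.$$
This identifies $H^0(M,L)$ with a subspace $V_{P,m}\subset H^2$. We denote its Wronskian by $W_{P,m}$. The divisor of $W_{P,m}$ is the restriction of $Z_L$ to $\{|z|<\rho\}$. The next lemma is proved in the Appendix.

\begin{lem}\label{doub}
The spaces $V_{P,m}$ satisfy (\ref{doubling}) with a constant $A$ depending only on $\rho$ and $\theta$.
\end{lem}

\begin{prop}\label{key}
Fix $0<\rho<1$, $0<r\leq1/8$ and $\ep>0$. For all large $j$ and all $P\in Y_{t(\rho)}$,
$$\max_{|\zeta|\leq r}\log|W_{P,N}(\zeta)|\geq-2\ep N^2.$$
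\end{prop}

\begin{proof}
Let $U\subset V_{P,N}$ be the span of the singular vectors of $J|_{V_{P,N}}$ with singular value at most $e^{-\ep N}$. Let $k=\dim U$, so that $Q_k(0)\geq e^{-\ep N^2}$.

Take $f=\sum a_n\zeta^n\in U$ with $\|f\|=1$, and let $s=fe$. Then $\sum_{n<N}|a_n|^2\leq e^{-2\ep N}$. On the annulus $e^{-\ep}\leq|\zeta|\leq e^{-\ep/2}$ we have
$$|f(\zeta)|\leq\frac{e^{-\ep N}+|\zeta|^N}{\sqrt{1-e^{-\ep}}}\leq\frac{2|\zeta|^N}{\sqrt{1-e^{-\ep}}}.$$
By (\ref{frame}), $|s|_h^2\leq C(\ep)\rho^{-2N}$ on this annulus.

On each circle about $0$ with radius in $[1,\rho'/\rho]$, the mean of $|f|^2|\zeta|^{-2N}$ is at least $\sum_{n\geq N}|a_n|^2\geq1/2$, for large $j$. Since $\alpha\leq2$, this gives $\|s\|_D^2\geq c(\rho)\rho^{-2N}$, where $D=\{|\zeta|<e^{-\ep}\}$ and $c(\rho)>0$.

By (\ref{GB}) and (\ref{num}), Lemma \ref{dim}(b) applies with $m=N$. So $k=o(|M|)=o(N)$, uniformly in $P$. The claim now follows from Lemma \ref{doub} and Proposition \ref{wr}.
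\end{proof}

\section{Equidistribution of Weierstrass Points}

Let $\Psi$ be the logarithm of the norm of the Wronskian section, computed with $h_0$ on $L$ and the hyperbolic metric on $K_M$. Away from the cusps and elliptic points,
\begin{equation}\label{PL}
\frac1{2\pi}\Delta\Psi=Z_L-Nd\,\nu-\frac{N(N-1)}{4\pi}dA.
\end{equation}
We first show that the Weierstrass points do not escape to the thin part.

\begin{lem}\label{thin}
For every $t>0$, $Z_L(M\setminus Y_t)=o(\deg Z_L)$.
\end{lem}

\begin{proof}
Take $\rho=1/2$, so that $t(\rho)<5$, and let $P\in Y_5$. By (\ref{upper}), the subharmonic function $u=N^{-2}\log|W_{P,0}|$ is at most $1$ on $|\zeta|\leq3/4$. Lemma \ref{doub} and Proposition \ref{wr} with $k=N$ show that $\max_{|\zeta|\leq1/8}u\geq-K$. The Riesz representation formula therefore bounds the $L^1$ norm of $\nabla u$ on $|\zeta|<1/2$ in terms of $\theta$. Near $P$,
$$\Psi=N^2u+\tfrac12N(\alpha+N-1)\log(1-|z|^2)+\text{const},$$
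and $\alpha\leq d\leq(1+1/\theta)N$. Hence
\begin{equation}\label{grad}
\int_{B(P,1/2)}|\nabla\Psi|\,dA\leq C(\theta)N^2\qquad\text{for all }P\in Y_5.
\end{equation}

We may assume $t\geq6$. The function $\chi=\min\{1,\max\{0,\iota-t\}\}$ is $1$-Lipschitz, vanishes off $Y_t$ and equals $1$ on $Y_{t+1}$. Integrating (\ref{grad}) over $P\in Y_5\setminus Y_{t+2}$ gives
$$\Big|\int\chi\,\Delta\Psi\Big|\leq\int_{Y_t\setminus Y_{t+1}}|\nabla\Psi|\,dA\leq C'(\theta)N^2|M\setminus Y_{t+2}|=o(N^2|M|).$$
By (\ref{PL}) and (\ref{num}), $\int\chi\,dZ_L\sim N^2|M|/4\pi\sim\deg Z_L$, which proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Fix $0<r<a\leq1/8$ and $\ep>0$, and put $b=2\artanh a<1$. Choose $\rho\in(a,1)$ so close to $1$ that
$$\frac12\log\frac1{1-a^2/\rho^2}\leq\frac12\log\frac1{1-a^2}+\ep,$$
and let $t=t(\rho)$. Define
$$\kappa(P,w)=\log^+\frac a{\tanh(\dist(P,w)/2)+r},\qquad I=\int_\D\log^+\frac a{|z|+r}\,dA.$$
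The kernel $\kappa$ vanishes when $\dist(P,w)\geq b$. As $r\to0$, $I$ increases to $2\pi\log\frac1{1-a^2}$.

Let $P\in Y_t$ and let $j$ be large. Proposition \ref{key} gives a point $z_0$ with $|z_0|\leq r$ and $\log|W_{P,N}(z_0/\rho)|\geq-2\ep N^2$. The Green function of the disc $\{|z|<a\}$ with pole $z_0$ is at least $\log^+\frac a{|z|+r}$. So the Poisson--Jensen formula and (\ref{upper}) yield
\begin{equation}\label{jensen}
\int\kappa(P,w)\,dZ_L(w)\leq N^2\Big(\frac12\log\frac1{1-a^2}+3\ep\Big).
\end{equation}

Let $\phi$ be as in the theorem. For $w\in Y_{t+1}$, the ball $B(w,b)$ lies in $Y_t$, and
$$I\,\phi(w)\leq\int_{Y_t}\kappa(P,w)\,(\phi(P)+b)\,dA(P).$$
Integrate this against $Z_L$ over $Y_{t+1}$ and use (\ref{jensen}). By Lemma \ref{thin} and (\ref{num}), we obtain
$$\frac1{\deg Z_L}\int_M\phi\,dZ_L\leq\frac{2\pi\log\frac1{1-a^2}+12\pi\ep}I\Big(\frac1{|M|}\int_M\phi\,dA+b\Big)+o(1),$$
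uniformly in $\phi$. Let $j\to\infty$, then $\ep,r\to0$, and finally $a\to0$. This bounds the difference in the theorem from above. Replacing $\phi$ by $1-\phi$ bounds it from below.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
In (i), $\inf_{M_j}\iota\to\infty$ (cf.\ \cite{DW} or \cite[\S4]{YZ}). In (ii), the curves converge to $\D$, because every sequence of pairwise non-conjugate congruence lattices does \cite{FR}. In both cases, apply Theorem \ref{main} to pull-backs of bounded Lipschitz functions on the base.

For (iii), by \cite{Mo} there are sets of surfaces, with probability tending to $1$, on which $|Y_t|/|M|\to1$ uniformly for each $t$. Theorem \ref{main} applies to every sequence chosen from these sets.
\end{proof}

\begin{proof}[Proof of Theorem \ref{local}]
Fix $w\in\D$ and put $P=p_j(w)$, so that $R=\iota(P)\to\infty$. Let $z$ be a centered coordinate at $P$, and let $G$ solve $\Delta G=2\pi(\delta_P-\nu)$ on $M$.

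\textbf{Step 1}: Compare $G$ with the Green function $\log|z|$ of the disc.

Let $\chi$ be a radial cut-off, equal to $1$ on $B(P,R-2)$ and to $0$ off $B(P,R-1)$, with first and second derivatives bounded independently of $j$. On the annulus between these balls, $\log|z|$ and its gradient are $O(e^{-R})$, while the area of the annulus is $O(e^R)$. So $E=G-\chi\log|z|$ satisfies $\Delta E=F\,dA$, where
$$\int F\,dA=0,\qquad\int F^2dA\leq C(e^{-R}+|Y_2|^{-1}).$$
The spectral gap gives $\int|\nabla E|^2dA\leq\lambda_*^{-1}\int F^2dA\to0$. On a ball of fixed radius about $P$ we have $F=-2\pi/|Y_2|\to0$. By interior estimates, the oscillation of $G-\log|z|$ on such a ball tends to $0$.

\textbf{Step 2}: Show that $\Psi$ is nearly maximal near $P$.

We may take $h_{P,N}=h_0e^{-2NG}$. Fix $0<a<\rho<1$. By (\ref{frame}) and Step 1, there are constants $c_j$ such that, uniformly on $|z|\leq a$,
$$N^{-2}\Psi=N^{-2}\log|W_{P,N}(z/\rho)|+\tfrac12\log(1-|z|^2)+c_j+o(1).$$
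By (\ref{upper}), the maximum of $N^{-2}\Psi$ on $|z|\leq a$ is at most
$$c_j+\frac12\log\frac{1-a^2}{1-a^2/\rho^2}+o(1).$$
By Proposition \ref{key}, its maximum on $|z|\leq r$, for $r\leq\min\{a,1/8\}$, is at least $c_j+\frac12\log(1-r^2)-o(1)$. We can take $\rho$ arbitrarily close to $1$ and $r$ arbitrarily small. Hence for all fixed $0<b_0<b_1$,
\begin{equation}\label{flat}
\sup_{B(P,b_1)}\Psi-\sup_{B(P,b_0)}\Psi=o(N^2).
\end{equation}

\textbf{Step 3}: Pass to the limit.

Put $u_j=N^{-2}\big(\Psi\circ p_j-\sup_{B(0,1)}\Psi\circ p_j\big)$. Since $w$ was arbitrary, (\ref{flat}) shows that $\sup_Bu_j\to0$ for every ball $B\Subset\D$. By (\ref{PL}), $u_j-\log(1-|z|^2)$ is subharmonic on any given relatively compact subset of $\D$ for large $j$.

Thus every subsequence of $\{u_j\}$ has a further subsequence converging in $L^1_{\rm loc}$ to an upper semicontinuous $u\leq0$. By Hartogs' lemma, $\max_{\bar B}u\geq0$ for every ball $B$ (cf.\ \cite[\S3.2]{Ho}). Upper semicontinuity forces $u\equiv0$. Hence $\Delta u_j\to0$ in the sense of distributions, and the theorem follows from (\ref{PL}) and (\ref{num}).
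\end{proof}

\begin{rmk}\label{example}
The condition $\bigcap_j\pi_1(M_j)=\{1\}$ in Corollary \ref{cor}(i) cannot be dropped. Let $M_0\to E$ be a ramified double covering of an elliptic curve, and let $M_j$ be its pull-back under multiplication by $2^j$ on $E$. This is a tower of normal unramified coverings of $M_0$, and its normalized Bergman metrics converge to a smooth form by \cite{BSW}.

At each of the $2g_j-2$ ramification points of $M_j\to E$, the anti-invariant holomorphic $1$-forms have $g_j-1$ distinct even vanishing orders. So each such point has weight at least $(g_j-1)(g_j-4)/2$, and together they carry total weight asymptotic to $g_j^3$. The Weierstrass points therefore converge to the uniform measure on the ramification points of $M_0\to E$.
\end{rmk}

\begin{rmk}
Some lower bound on $N_j$ is needed in Theorem \ref{main}, as $L_j=\mathcal O(P_j)$ shows. We do not know whether $N_j\geq\theta g_j$ can be weakened.
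\end{rmk}

\section{Appendix}

We prove Lemma \ref{doub} by the truncation argument familiar from elliptic equations with measure data (cf.\ \cite{BG}). It uses no global geometry of $M$.

\begin{proof}[Proof of Lemma \ref{doub}]
Here $C$ denotes constants depending only on $\rho$. Let $s=fe\neq0$ and $u=\log|s|_h$. By (\ref{metric}), $\Delta u=2\pi(\mu_+-\mu_-)$ with positive measures $\mu_\pm$ of mass $d$. The function $u$ is $C^1$ apart from finitely many logarithmic singularities. For real $a$ and $y>0$, the truncation $T=\min\{y,\max\{0,u-a\}\}$ is Lipschitz and is constant near these singularities. Therefore
$$\int_M|\nabla T|^2dA=-\int_MT\,\Delta u\leq2\pi dy.$$
The same estimate holds with $-u$ in place of $u$.

Let $u_0$ be a median of $u$ on $D'=\{|z|<\rho'\}$ for Lebesgue measure. The truncations of $\pm(u-u_0)$ to $[0,y]$ vanish on at least half of $D'$. By the Sobolev--Poincar\'e inequality, their $L^4(D')$ norms are at most $C\sqrt{dy}$. So the set $\{|u-u_0|\geq y\}\cap D'$ has measure at most $Cd^2/y^2$, and $\|u-u_0\|_{L^1(D')}\leq Cd$.

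By (\ref{frame}),
$$\log|f|=u+m\log|z|-\tfrac\alpha2\log(1-|z|^2),\qquad0\leq m,\alpha\leq d.$$
Hence $\|\log|f|-u_0\|_{L^1(D')}\leq Cd$. It follows that $\log|f|\geq u_0-Cd$ at some point of $\{|z|\leq\rho/4\}$. Since $\log|f|$ is subharmonic, also $\log|f|\leq u_0+Cd$ on $\{|z|\leq\rho\}$. Together with $d\leq(1+1/\theta)N$, these two bounds give (\ref{doubling}).
\end{proof}

\end{document}
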